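\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Non-Equilibrium Fluctuations of Random Interfaces\\ in Every Dimension}
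\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove the central limit theorem around the hydrodynamic limit for the
Ginzburg-Landau $\nabla\phi$ interface model with a uniformly convex potential,
in every dimension and from every square integrable initial profile. The limit
solves the linearized hydrodynamic equation driven by space-time white noise.
The theorem allows weak asymmetry and slope-dependent noise, and needs neither
reversibility nor any knowledge of the invariant measures. In particular it
covers evolutional models of Young diagrams with real heights in any dimension.
We also obtain the moderate deviations, and the static fluctuations around
curved limit shapes.
\end{abstract}

\section{Introduction}

Funaki and Sasada \cite{FS} obtained the hydrodynamic limit for dynamics of
two-dimensional Young diagrams, and Funaki, Sasada, Sauer and Xie \cite{FSSX}
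described the fluctuations around it. The limit found there is a linear
stochastic partial differential equation (SPDE). Its drift is the linearization
of the hydrodynamic equation, its noise depends on the macroscopic slope, and
its invariant measure is the Gaussian field of the static fluctuations. The
proof goes through the microscopic Hopf-Cole transformation, and is therefore
confined to curves and to special rates. In this paper we show that the same
picture holds for interfaces over a lattice of any dimension $d$, without exact
solvability.

Beyond solvable models, fluctuations out of equilibrium have been reached by
entropy estimates. Chang and Yau \cite{CY} treated the one-dimensional
Ginzburg-Landau model, Jara and Menezes \cite{JM} weakly asymmetric exclusion
processes in $d\le3$, and recently Landim and Sethuraman \cite{LS} gradient
exclusion processes with speed change, again in $d\le3$. These works use product
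reference measures. For an interface with $d\ge2$ no such measure is available,
since the height differences have long-range correlations even in equilibrium.
The basic example is the $\nabla\phi$ model. Its hydrodynamic limit is due to
Funaki and Spohn \cite{FSp}; see \cite{Ni} for boundary conditions and \cite{AD}
for a rate of convergence. Its fluctuations are known around flat surfaces,
statically by \cite{NS}, \cite{M} and for the equilibrium dynamics by Giacomin,
Olla and Spohn \cite{GOS}. To our knowledge, the non-equilibrium problem was
open for every $d\ge2$ and every non-quadratic potential.

We solve this problem for a class of dynamics which contains the $\nabla\phi$
model. The hydrodynamic solution need not be smooth, the domain is arbitrary,
and the nonlinearity of the drift need not be small. The class also contains
dynamics of real-valued plane partitions and of their higher dimensional
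analogues. It does not contain integer-valued plane partitions, for which the
question is left open.

The proof uses neither entropy production nor a Boltzmann-Gibbs principle. By
the Clark-Ocone formula, the fluctuation is exactly a martingale, whose
integrand is the response of the observable to a small change of the surface at
one site. The central limit theorem then follows from a law of large numbers for
this response. No rate of convergence is needed in that law, and this is why the
dimension plays no role. Several ideas are borrowed. Relating fluctuations to
the homogenization of a linearized equation goes back to \cite{NS}, \cite{GOS}.
That linearization commutes with homogenization was shown for elliptic equations
in \cite{AFK}, \cite{FN}, and is behind the regularity of the surface tension in
\cite{AW}, \cite{AD}. Our correctors are built in the spirit of \cite{CDS}, and
we use a two-scale expansion as in \cite{AD}, in the unfolded form of \cite{NV}.
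The main new step is Proposition \ref{prop:resp}, the strong convergence of the
response along a non-equilibrium trajectory.

Section 2 introduces the model and states the hydrodynamic limit, the central
limit theorem and the moderate deviations as Theorems \ref{thm:hl},
\ref{thm:clt} and \ref{thm:mdp}. They are proved in Sections 3 and 4. Section 5
treats the invariant measures and the static fluctuations.

Throughout, $\lan\cdot,\cdot\ran$ and $\|\cdot\|$ are the inner product and the
norm of $L^2(D)$, where $D$ is the domain of the model. We fix $T>0$, set
$Q=(0,T)\times D$ and write $\tn{X}^2=E\int_Q|X|^2$. The space $H^{-1}(D)$ is
the dual of $H^1_0(D)$. Constants $C$ never depend on $N$.

\section{Main Results}

Fix a finite set $\cN\subset\Z^d$ containing the unit vectors $e_1,\dots,e_d$.
For a function $\phi$ on $\Z^d$ and $N\ge1$, put
\[
\nabla_N\phi(x)=\bigl(N\{\phi(x+y)-\phi(x)\}\bigr)_{y\in\cN}\in\R^\cN,
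\]
and let $\nabla_N^*$ be the adjoint of $\nabla_N$. For $p\in\R^d$ put
$\iota p=(p\cdot y)_{y\in\cN}$, and let $\iota^*$ be the adjoint of $\iota$.
The coefficients of the model are $C^1$ functions $F:\R^\cN\to\R^\cN$ and
$G,\sigma:\R^\cN\to\R$ with bounded first derivatives. We assume that $\sigma$
is bounded and that, for some $c_0>0$,
\begin{equation}\label{eq:ell}
2\,z\cdot F'(q)z-(\sigma'(q)z)^2\ge c_0|z|^2,\qquad q,z\in\R^\cN.
\end{equation}
Integrating along a segment and using Jensen's inequality, we get
\begin{equation}\label{eq:mon}
2(F(q)-F(q'))\cdot(q-q')-(\sigma(q)-\sigma(q'))^2\ge c_0|q-q'|^2.
\end{equation}

Let $D$ be any non-empty open subset of the torus $\T^d=[0,1)^d$. The choice
$D=\T^d$ gives periodic boundary conditions. Let $f\in C(\T^d)$, and let the
boundary datum $b$ be the sum of a linear function and a smooth periodic one.
Denote by $D_N$ the set of $x\in\{0,\dots,N-1\}^d$ such that $x/N$ is at
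distance more than $(\sqrt d+\max_{\cN}|y|)/N$ from $\T^d\setminus D$. We
identify a lattice function $e$ with the step function $u\mapsto e([Nu])$. The
periodic lattice functions vanishing outside $D_N$ then form a subspace $\cH_N$
of $L^2(D)$. Put $b^N(x)=b(x/N)$. The interface $\phi_t\in Nb^N+\cH_N$ evolves by
\begin{equation}\label{eq:sde}
d\phi_t(x)=\Bigl\{-\nabla_1^*F(\nabla_1\phi_t)(x)
+\tfrac1N G(\nabla_1\phi_t(x))+\tfrac1Nf(\tfrac xN)\Bigr\}dt
+\sigma(\nabla_1\phi_t(x))\,dB_t(x)
\end{equation}
for $x\in D_N$. Here the $B(x)$ are independent Brownian motions, independent of
$\phi_0$. The term $G$ is a weak asymmetry, as in \cite{FSSX}. We have two
examples in mind, in both of which $V\in C^2(\R)$ and $0<c_-\le V''\le c_+$.

\begin{enumerate}
\item[(A)] \emph{The $\nabla\phi$ model.} Here $\cN=\{e_1,\dots,e_d\}$,
$F_y(q)=V'(q_y)$, $\sigma=\sqrt2$ and $G=0$.
\item[(B)] \emph{Young diagrams with real heights.} Here
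$\cN=\{\pm e_1,\dots,\pm e_d\}$, $F_{\pm e_i}(q)=\pm\frac12V'(\pm q_{\pm e_i})$,
$D=\T^d$, $f=0$, $G$ is arbitrary, and $\sigma(q)=\kappa\prod_y\tanh q_y$ with
$2d\kappa^2<c_-$.
\end{enumerate}

\begin{rem}
In (B), for large $N$, a surface which is non-increasing in every coordinate
direction stays so. It thus bounds a periodic $(d+1)$-dimensional Young diagram
at all times. Indeed, $\eta=\phi(\cdot+e_k)-\phi$ has a drift of the form
$\sum_ya_t(x,y)\{\eta(x+y)-\eta(x)\}$ with $0\le a_t\le C$, and its noise
coefficients at $x$ are bounded by $|\kappa\eta(x)|$. Hence
$E\sum_x(\eta_t(x)^+)^2=0$ by It\^o's formula and Gronwall's inequality.
\end{rem}

The scaled height $h^N(t)=\phi_{N^2t}/N\in b^N+\cH_N$ satisfies, on $D_N$,
\begin{equation}\label{eq:scaled}
dh^N=\bigl\{-\nabla_N^*F(\nabla_Nh^N)+G(\nabla_Nh^N)+f\bigr\}dt
+\sigma(\nabla_Nh^N)\,dw^N,
\end{equation}
where the $w^N_t(x)=B_{N^2t}(x)/N$ are standard Brownian motions. Consider
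\eqref{eq:sde} on $\Z^d$ with $G=f=0$. We show in Lemma \ref{lem:cor} that, for
each $p\in\R^d$, the gradient $\nabla_1\phi$ has a unique stationary version
$\Xi_p$ which is a square integrable functional of the past noise and has mean
$\iota p$. Set
\[
\bar F(p)=\iota^*E[F(\Xi_p)],\qquad \bar G(p)=E[G(\Xi_p)],\qquad
\chi(p)=E[\sigma(\Xi_p)^2].
\]
The same lemma shows that $\bar F$ and $\bar G$ are $C^1$ with bounded
derivatives, and that $\bar F'$ is uniformly positive. In (A) with even $V$,
$\bar F$ is the gradient of the surface tension, see \cite{FSp}.

Let $\cW$ be the space of $v\in L^2(0,T;H^1_0(D))$ with
$\partial_tv\in L^2(0,T;H^{-1}(D))$. It embeds into $C([0,T],L^2(D))$. By the
theory of monotone operators \cite{L}, for each $h_0\in L^2(D)$ the equation
\begin{equation}\label{eq:pde}
\partial_th=\dv\bar F(\nabla h)+\bar G(\nabla h)+f,\qquad h(0)=h_0,
\end{equation}
has a unique solution $h\in b+\cW$.

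\begin{thm}[Hydrodynamic limit]\label{thm:hl}
If $E\|h^N(0)-h_0\|^2\to0$, then $\sup_{t\le T}E\|h^N(t)-h(t)\|^2\to0$.
\end{thm}

Our main object is the fluctuation field
\[
\Psi^N(t,u)=N^{d/2}\bigl(h^N(t,u)-E[h^N(t,u)]\bigr).
\]
For a function $\Phi$ on $b^N+\cH_N$, we write $\grad\Phi\in\cH_N$ for its
gradient with respect to $\lan\cdot,\cdot\ran$.

\begin{assum}\label{as}
\begin{enumerate}
\item[(1)] $E\|h^N(0)-h_0\|^2\to0$ for some $h_0\in L^2(D)$.
\item[(2)] $N^d\Var\Phi(h^N(0))\le CE\|\grad\Phi(h^N(0))\|^2$ for all
$\Phi\in C^1$ with bounded gradient.
\item[(3)] There is a random linear functional $\Psi_0$ on $L^2(D)$ such that
$\lan\Psi^N(0),g\ran$ converges in law to $\lan\Psi_0,g\ran$ for every $g$.
\end{enumerate}
\end{assum}

Every deterministic sequence converging in $L^2(D)$ satisfies these conditions,
with $\Psi_0=0$. Local Gibbs states are discussed in Section 5.

\begin{thm}[Central limit theorem]\label{thm:clt}
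Under Assumption \ref{as}, $\Psi^N$ converges to the solution $\Psi$ of the SPDE
\begin{equation}\label{eq:spde}
\partial_t\Psi=\dv\bigl(\bar F'(\nabla h)\nabla\Psi\bigr)
+\bar G'(\nabla h)\cdot\nabla\Psi+\sqrt{\chi(\nabla h)}\,\dot W,
\qquad\Psi(0)=\Psi_0,
\end{equation}
with zero boundary values, where $\dot W$ is a space-time white noise
independent of $\Psi_0$. The convergence holds in law for every vector
$(\lan\Psi^N(t_i),g_i\ran)_{i\le n}$ with $t_i\in[0,T]$ and $g_i\in L^2(D)$,
and weakly on $C([0,T],H^{-m}_{\rm loc}(D))$ for $m>d/2+1$.
\end{thm}

The SPDE is understood in its mild form. Its deterministic part is uniformly
parabolic with bounded measurable coefficients, and so defines evolution
operators $U(t,s)$ on $L^2(D)$. The function $s\mapsto U(t,s)^*g$ solves the
adjoint equation and is continuous in $L^2(D)$. The solution of \eqref{eq:spde} is
\begin{equation}\label{eq:mild}
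\lan\Psi(t),g\ran=\lan\Psi_0,U(t,0)^*g\ran
+\int_0^t\!\!\int_D(U(t,s)^*g)\sqrt{\chi(\nabla h)}\;W(dsdu).
\end{equation}

The Gaussian description remains valid on all scales below that of the large
deviations.

\begin{thm}[Moderate deviations]\label{thm:mdp}
Let $h^N(0)\to h_0$ in $L^2(D)$ be deterministic, and let $a_N\to\infty$ with
$a_N=o(N^{d/2})$. Then, for all $t_i\in[0,T]$ and $g_i\in L^2(D)$,
\[
\lim_{N\to\infty}\frac1{a_N^2}\log E\exp\Bigl\{a_N\sum_{i\le n}
\lan\Psi^N(t_i),g_i\ran\Bigr\}
=\frac12\Var\Bigl(\sum_{i\le n}\lan\Psi(t_i),g_i\ran\Bigr).
\]
\end{thm}

\begin{rem}
The field is centered at its mean, and not at $h$ as in \cite{FSSX}, \cite{LS}.
This cannot be avoided in high dimensions: even for quadratic $V$ and smooth
data, the discretization error is in general at least of order $N^{-2}$. We do
not study when the two centerings agree.
\end{rem}

\section{Proof of Theorem \ref{thm:hl}}

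We prove a two-scale estimate, Proposition \ref{prop:two}, for equations with
random coefficients. It is applied to $h^N$ in this section and to the
linearized dynamics in the next one.

\subsection{Stationary Correctors}

In this subsection norms and inner products in $u$ refer to the unit cube. We
put $\|e\|_{1,N}=\|e\|+\|\nabla_Ne\|$.

Extend $B$ to a family of independent two-sided Brownian motions indexed by
$\Z^d$. Let $\LL$ be the space of square integrable functionals of their
increments before time $0$. For $X\in\LL$, let $X(t,x)$ be the same functional
of the noise shifted by $(t,x)$. This is an adapted stationary field, ergodic
under the shift in each direction $e_i$. For a family $X=(X_{t,u})_{(t,u)\in Q}$
of elements of $\LL$, put
\[
X^N(t,u)=X_{t,u}(N^2t,[Nu]).
\]
A single element of $\LL$ is regarded as a constant family. For each $(t,u)$,
$X^N(t,u)$ has the law of $X_{t,u}$. In particular
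\begin{equation}\label{eq:iso}
\tn{X^N}=\|X\|_{L^2(Q;\LL)}\quad\text{for every }N.
\end{equation}

\begin{lem}\label{lem:av}
{\rm(i)} Let $X\in\LL$ be centered and $\theta\in C^\infty([0,T];
C_c^\infty((0,1)^d))$. There are random $\beta_N(t)$ with
$\sup_tE\beta_N(t)^2\to0$ such that, for all lattice functions $e$,
\[
|\lan X^N(t),\theta(t)e\ran|\le\beta_N(t)\|e\|_{1,N}.
\]
{\rm(ii)} If $X\in L^1(Q;\LL)$, then $\int_QX^N\to\int_QE[X]$ in $L^1(P)$.
\end{lem}

\begin{proof}
Cut the lattice into blocks of side $[\sqrt N]$. By the Poincar\'e inequality,
$\theta e$ differs from its block averages by at most $CN^{-1/2}\|e\|_{1,N}$ in
norm. The block averages of $X$ tend to $0$ in $L^2(P)$ by the mean ergodic
theorem. This gives (i). Taking $e=1$, we get (ii) for finite sums
$\sum_k\theta_kX_k$, and these are dense in $L^1(Q;\LL)$.
\end{proof}

Let $\cS$ be the set of triples $(\Xi,J,\Lambda)\in\LL^\cN\times\LL^\cN\times\LL$
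for which there are $p\in\R^d$ and an adapted process $\psi(t,x)$, $t\ge0$, with
$\psi(0,0)=0$ and
\begin{equation}\label{eq:S}
E[\Xi]=\iota p,\qquad\Xi(t,x)=\iota p+\nabla_1\psi(t,x),\qquad
d\psi=-\nabla_1^*J\,dt+\Lambda\,dB.
\end{equation}
We call $p$ the slope and $\psi$ the potential of the triple. Both are
determined by it through bounded linear maps: $\psi(0,\cdot)$ by summation along
lattice paths, and then $\psi(t,\cdot)$ by integration. Hence $\cS$ is a closed
linear subspace. The scaled potential $\psi^N(t,u)=\psi(N^2t,[Nu])/N$ satisfies
\[
\nabla_N\psi^N=\Xi^N-\iota p,\qquad
d\psi^N=-\nabla_N^*(J^N-E[J])\,dt+\Lambda^N\,dw^N.
\]

\begin{lem}\label{lem:S}
For every triple in $\cS$ we have
$\sup_{t\le T}\sup_{u\in[0,1)^d}E[\psi^N(t,u)^2]\to0$, and
\begin{equation}\label{eq:id}
E[2J\cdot\Xi-\Lambda^2]=2\,\iota p\cdot E[J].
\end{equation}
\end{lem}

\begin{proof}
For $x\in\{0,\dots,N\}^d$, $\psi(t,x)-\psi(t,0)$ is a sum of $d$ ergodic sums,
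each of at most $N$ translates of one of the centered variables $\Xi_{e_i}-p_i$.
It is therefore $o(N)$ in $L^2(P)$, uniformly in $t$ and $x$. So it is enough to
prove that $\lan\psi^N(t),\theta\ran\to0$ in $L^2(P)$, uniformly in $t$, for one
$\theta\in C_c^\infty((0,1)^d)$ with $\int\theta=1$. At $t=0$ this follows from
$\psi(0,0)=0$. The drift $-\lan J^N-E[J],\nabla_N\theta\ran$ tends to $0$ by
Lemma \ref{lem:av}(i), and the martingale part has variance $O(N^{-d})$. The
first assertion follows.

It\^o's formula gives
\[
E\lan\theta,\psi^N(T)^2-\psi^N(0)^2\ran
=\int_0^TE\bigl[-2\lan\nabla_N(\theta\psi^N),J^N\ran
+\lan\theta,(\Lambda^N)^2\ran\bigr]dt.
\]
By the first assertion the left side tends to $0$, and
$\nabla_N(\theta\psi^N)=\theta(\Xi^N-\iota p)+o(1)$ in mean square. Stationarity
now gives \eqref{eq:id}.
\end{proof}

\begin{lem}\label{lem:cor}
{\rm(i)} For each $p\in\R^d$ there is a unique $\Xi_p$ such that
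$(\Xi_p,F(\Xi_p),\sigma(\Xi_p))$ belongs to $\cS$ and has slope $p$. The map
$p\mapsto\Xi_p\in\LL^\cN$ is Lipschitz.

{\rm(ii)} For $p,q\in\R^d$ there is a unique $\Theta=\Theta_{p,q}$ such that
$(\Theta,F'(\Xi_p)\Theta,\sigma'(\Xi_p)\Theta)$ belongs to $\cS$ and has slope
$q$. It is linear in $q$ and continuous in $p$, and $\|\Theta\|_\LL\le C|q|$.

{\rm(iii)} $\bar F$ and $\bar G$ are $C^1$, with
\[
\bar F'(p)q=\iota^*E[F'(\Xi_p)\Theta_{p,q}],\qquad
\bar G'(p)\cdot q=E[G'(\Xi_p)\Theta_{p,q}],\qquad
2q\cdot\bar F'(p)q\ge c_0|q|^2.
\]
\end{lem}

\begin{proof}
(i) For $\e>0$, solve
\[
d\psi=\{-\e\psi-\nabla_1^*F(\iota p+\nabla_1\psi)\}dt
+\sigma(\iota p+\nabla_1\psi)\,dB
\]
on $\Z^d$ by Picard iteration, starting from $0$ at time $-n$. The solutions are
jointly stationary in space, so we may sum by parts under the expectation.
It\^o's formula and \eqref{eq:mon} then show that
$E[\psi^2]\le\|\sigma\|_\infty^2/2\e$, and that the mean square difference of
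two solutions decays at least like $e^{-2\e t}$. Letting $n\to\infty$, we obtain
a stationary solution $\psi^\e\in\LL$. With $\Xi^\e=\iota p+\nabla_1\psi^\e$,
$J^\e=F(\Xi^\e)$ and $\Lambda^\e=\sigma(\Xi^\e)$, it satisfies
\begin{equation}\label{eq:eps}
2\e E[(\psi^\e)^2]+E[2J^\e\cdot(\Xi^\e-\iota p)-(\Lambda^\e)^2]=0.
\end{equation}
Since $E[\Xi^\e]=\iota p$, it follows from \eqref{eq:mon} that $\Xi^\e$ is
bounded in $\LL^\cN$. Also $\e\psi^\e\to0$ in $\LL$. Along a sequence $\e\to0$,
the triple $(\Xi^\e,J^\e,\Lambda^\e)$ therefore converges weakly to some
$(\Xi,J,\Lambda)\in\cS$ of slope $p$. By \eqref{eq:eps} and \eqref{eq:id},
\[
\limsup E[2J^\e\cdot\Xi^\e-(\Lambda^\e)^2]\le2\,\iota p\cdot E[J]
=E[2J\cdot\Xi-\Lambda^2].
\]
Using \eqref{eq:mon} and expanding the products, we conclude that
\begin{align*}
c_0\limsup E|\Xi^\e-\Xi|^2
&\le\limsup E\bigl[2(J^\e-F(\Xi))\cdot(\Xi^\e-\Xi)
-(\Lambda^\e-\sigma(\Xi))^2\bigr]\\
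&\le-E[(\Lambda-\sigma(\Xi))^2]\le0.
\end{align*}
Thus the convergence is strong, $J=F(\Xi)$ and $\Lambda=\sigma(\Xi)$. Next apply
\eqref{eq:id} to the difference of two such triples, with slopes $p$ and $p'$:
\[
c_0\|\Xi_p-\Xi_{p'}\|_\LL^2\le2\,\iota(p-p')\cdot E[F(\Xi_p)-F(\Xi_{p'})]
\le C|p-p'|\,\|\Xi_p-\Xi_{p'}\|_\LL.
\]
This proves uniqueness and the Lipschitz bound.

(ii), (iii) The quotients $(\Xi_{p+\e q}-\Xi_p)/\e$ are bounded by $C|q|$ in
$\LL^\cN$. Let $\Theta$ be a weak limit point as $\e\to0$. Since $F'$ is bounded
and continuous and $\Xi_{p+\e q}\to\Xi_p$ strongly, the corresponding quotients
of $F(\Xi_\cdot)$ converge weakly to $F'(\Xi_p)\Theta$. The same holds for
$\sigma$ and $G$. As $\cS$ is weakly closed, $\Theta$ has the property in (ii).
Uniqueness, and hence linearity, follows from \eqref{eq:id} and \eqref{eq:ell}.
So the whole family of quotients converges weakly, and the formulas in (iii)
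hold for directional derivatives.

For the continuity, let $\Theta=\Theta_{p,q}$, $\Theta'=\Theta_{p',q}$ and
\[
\rho=\|(F'(\Xi_p)-F'(\Xi_{p'}))\Theta\|_\LL
+\|(\sigma'(\Xi_p)-\sigma'(\Xi_{p'}))\Theta\|_\LL.
\]
The difference of the two triples has slope $0$, so \eqref{eq:id} and
\eqref{eq:ell} give $c_0\|\Theta-\Theta'\|_\LL^2\le
C\rho\|\Theta-\Theta'\|_\LL+C\rho^2$. By dominated convergence $\rho\to0$ as
$p'\to p$. Thus the directional derivatives are continuous. Finally,
\eqref{eq:id} and \eqref{eq:ell} give
$2q\cdot\bar F'(p)q\ge c_0E|\Theta|^2\ge c_0|q|^2$.
\end{proof}

\begin{rem}
We have $\chi(p)>0$ whenever $\sigma(\iota p)\ne0$. Indeed, if $\chi(p)=0$, then
\eqref{eq:id} applied to $(\Xi_p-\iota p,F(\Xi_p)-F(\iota p),0)$ gives
$\Xi_p=\iota p$. In (B), the noise in \eqref{eq:spde} is thus present wherever
no component of $\nabla h$ vanishes.
\end{rem}

\subsection{A Two-Scale Estimate}

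We will use that the multilinear interpolation $\hat e$ of $e\in\cH_N$ belongs
to $H^1_0(D)$, and that
\begin{equation}\label{eq:int}
\|\hat e\|_{H^1}\le C\|e\|_{1,N},\qquad
\|\hat e-e\|\le CN^{-1}\|e\|_{1,N}.
\end{equation}
Moreover $\nabla_Ne$ vanishes outside $D$, so summation by parts produces no
boundary terms.

Let $A^N(q)\in\R^\cN$ and $S^N(q),R^N(q)\in\R$ be progressively measurable
random functions of $(t,x)$ and $q\in\R^\cN$. Assume that they are Lipschitz in
$q$ with a fixed constant, and that $(A^N,S^N)$ satisfies \eqref{eq:mon} in
place of $(F,\sigma)$. The filtration may be any one for which the $B(x)$ are
Brownian motions. Let $v^N\in b^N+\cH_N$ be a square integrable solution of
\[
dv^N=\bigl\{-\nabla_N^*A^N(\nabla_Nv^N)+R^N(\nabla_Nv^N)\bigr\}dt
+S^N(\nabla_Nv^N)\,dw^N\quad\text{on }D_N.
\]

\begin{prop}\label{prop:two}
Let $v\in b+\cW$, $(\Xi,J,\Lambda)\in L^2(Q;\cS)$ and $\Gamma\in L^2(Q;\LL)$
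satisfy
\begin{equation}\label{eq:macro}
E[\Xi]=\iota\nabla v,\qquad\partial_tv=\dv\iota^*E[J]+E[\Gamma].
\end{equation}
Assume that $E\|v^N(0)-v(0)\|^2\to0$ and
\begin{equation}\label{eq:res}
\tn{A^N(\Xi^N)-J^N}+\tn{S^N(\Xi^N)-\Lambda^N}+\tn{R^N(\Xi^N)-\Gamma^N}\to0.
\end{equation}
Then $\sup_{t\le T}E\|v^N(t)-v(t)\|^2\to0$ and $\tn{\nabla_Nv^N-\Xi^N}\to0$.
\end{prop}

\begin{proof}
Fix $\e>0$. The constants $C$ below do not depend on $\e$, and $o(1)$ refers to
$N\to\infty$ at fixed $\e$. Choose $\tilde v\in b+C^\infty([0,T];C_c^\infty(D))$
within distance $\e$ of $v$ in $\cW$. Choose also a finite sum
\[
(\tilde\Xi,\tilde J,\tilde\Lambda,\tilde\Gamma)
=\sum_k\theta_k\,(\Xi_k,J_k,\Lambda_k,\Gamma_k)
\]
within distance $\e$ of $(\Xi,J,\Lambda,\Gamma)$ in $L^2$. Here
$(\Xi_k,J_k,\Lambda_k)\in\cS$, $\Gamma_k\in\LL$, and $\theta_k$ is smooth with
compact support in $(0,T)\times(D\cap(0,1)^d)$. From now on smooth functions are
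evaluated at lattice points, which changes all norms by $o(1)$. With $\psi_k$
the potentials, define
\[
z=\tilde v+\sum_k\theta_k\psi_k^N .
\]
Then $v^N-z\in\cH_N$ for large $N$. By Lemma \ref{lem:S},
$\nabla_Nz=\iota\nabla\tilde v+\tilde\Xi^N-E[\tilde\Xi]+o(1)$. Hence
\eqref{eq:iso} and \eqref{eq:macro} give
\begin{equation}\label{eq:z}
\sup_{t\le T}E\|z(t)-v(t)\|^2+\tn{\nabla_Nz-\Xi^N}^2\le C\e^2+o(1).
\end{equation}

The martingale part of $z$ is $\int\tilde\Lambda^Ndw^N$, and its drift is
\[
\mu=\partial_t\tilde v+\sum_k\partial_t\theta_k\,\psi_k^N
-\sum_k\theta_k\nabla_N^*(J_k^N-E[J_k]).
\]
We claim that, for all $e\in\cH_N$,
\begin{equation}\label{eq:drift}
\bigl|\lan e,\mu\ran+\lan\nabla_Ne,\tilde J^N\ran-\lan e,\tilde\Gamma^N\ran\bigr|
\le\gamma_N(t)\|e\|_{1,N},\qquad E\int_0^T\gamma_N^2\,dt\le C\e^2+o(1).
\end{equation}
Put $\ell=\partial_t\tilde v-\dv\iota^*E[\tilde J]-E[\tilde\Gamma]$. The
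expression inside the absolute value is the sum of the following terms.
\begin{itemize}
\item $\lan e,\ell\ran$. The function $\ell$ is smooth, and by \eqref{eq:macro}
its norm in $L^2(0,T;H^{-1}(D))$ is at most $C\e$. So \eqref{eq:int} gives the
required bound.
\item $\lan e,\dv\iota^*E[\tilde J]+\nabla_N^*E[\tilde J]\ran$, which is
$O(N^{-1})\|e\|$.
\item $\sum_k\lan e,\partial_t\theta_k\psi_k^N\ran$, which is negligible by
Lemma \ref{lem:S}.
\item $-\sum_k\lan\nabla_N(\theta_ke)-\theta_k\nabla_Ne,J_k^N-E[J_k]\ran$. Here
$\nabla_N(\theta_ke)-\theta_k\nabla_Ne=e\,\iota\nabla\theta_k$ up to an error of
norm $O(N^{-1})\|e\|_{1,N}$, so Lemma \ref{lem:av}(i) applies.
\item $-\sum_k\lan\theta_ke,\Gamma_k^N-E[\Gamma_k]\ran$, to which Lemma
\ref{lem:av}(i) applies directly.
\end{itemize}
This proves \eqref{eq:drift}. Now take $e=v^N-z$. By It\^o's formula,
\begin{align*}
\frac d{dt}E\|e\|^2\le E\Bigl[&-2\lan\nabla_Ne,A^N(\nabla_Nv^N)-\tilde J^N\ran
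+\|S^N(\nabla_Nv^N)-\tilde\Lambda^N\|^2\\
&+2\lan e,R^N(\nabla_Nv^N)-\tilde\Gamma^N\ran+2\gamma_N\|e\|_{1,N}\Bigr].
\end{align*}
Add and subtract the values of $A^N,S^N,R^N$ at $\nabla_Nz$. By \eqref{eq:mon},
the Lipschitz bounds and Young's inequality,
\[
\frac d{dt}E\|e\|^2+\frac{c_0}2E\|\nabla_Ne\|^2\le CE\|e\|^2+CE[\gamma_N^2+r_N^2],
\]
where $r_N=\|A^N(\nabla_Nz)-\tilde J^N\|+\|S^N(\nabla_Nz)-\tilde\Lambda^N\|
+\|R^N(\nabla_Nz)-\tilde\Gamma^N\|$. From \eqref{eq:z}, \eqref{eq:res} and
\eqref{eq:iso} we get $E\int_0^Tr_N^2\,dt\le C\e^2+o(1)$. The same bound holds
for $E\|e(0)\|^2$. Gronwall's inequality yields
$\sup_tE\|e\|^2+\tn{\nabla_Ne}^2\le C\e^2+o(1)$. Combine this with \eqref{eq:z}
and let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hl}]
Apply Proposition \ref{prop:two} to \eqref{eq:scaled}, with $v=h$,
$\Xi_{t,u}=\Xi_{\nabla h(t,u)}$, $J=F(\Xi)$, $\Lambda=\sigma(\Xi)$ and
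$\Gamma=G(\Xi)+f$. Then \eqref{eq:macro} is the equation \eqref{eq:pde}. The
first two terms in \eqref{eq:res} vanish, and the third is the discretization
error of $f$.
\end{proof}

From now on $\Xi$ denotes this family. The proof has also given the local
equilibrium
\begin{equation}\label{eq:le}
\tn{\nabla_Nh^N-\Xi^N}\to0.
\end{equation}

\section{Proof of Theorems \ref{thm:clt} and \ref{thm:mdp}}

Section 4.1 derives the SPDE from Proposition \ref{prop:resp}, which is proved
in Section 4.2. Tightness and moderate deviations follow in Sections 4.3 and 4.4.

\subsection{Derivation of the SPDE \eqref{eq:spde}}

Fix $t\in[0,T]$ and $g\in L^2(D)$. For $s\le t$ and $\zeta\in b^N+\cH_N$, put
\[
\Phi^N_s(\zeta)=E[\lan h^N(t),g\ran\mid h^N(s)=\zeta].
\]
The coefficients of \eqref{eq:scaled} are $C^1$ with bounded derivatives, so its
solution is continuously differentiable in mean square with respect to $\zeta$.
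The derivative $v^N$ in a direction $v^N(s)\in\cH_N$ solves, on $D_N$,
\begin{equation}\label{eq:tan}
dv^N=\bigl\{-\nabla_N^*(F'\nabla_Nv^N)+G'\nabla_Nv^N\bigr\}dt
+\sigma'\nabla_Nv^N\,dw^N,
\end{equation}
where $F',G',\sigma'$ are evaluated at $\nabla_Nh^N$. It\^o's formula and
\eqref{eq:ell} give
\begin{equation}\label{eq:en}
\sup_{s\le r\le T}E\|v^N(r)\|^2+E\int_s^T\|\nabla_Nv^N\|^2dr\le C\|v^N(s)\|^2.
\end{equation}
Thus $\Phi^N_s$ is $C^1$, and the \emph{response} $K^N_s=\grad\Phi^N_s$ satisfies
\begin{equation}\label{eq:K}
\lan K^N_s(\zeta),v^N(s)\ran=E\lan v^N(t),g\ran,\qquad
\sup_\zeta\|K^N_s(\zeta)\|\le C\|g\|.
\end{equation}
The Malliavin derivative of $h^N$ with respect to $w^N_s(x)$ is the solution of
\eqref{eq:tan} started from $\sigma(\nabla_Nh^N(s,x))1_{\{x\}}$. Hence the
Clark-Ocone formula, see \cite[Sections 1.3 and 2.2]{Nu}, reads
\begin{equation}\label{eq:CO}
\lan h^N(t),g\ran=\Phi^N_0(h^N(0))
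+\int_0^t\bigl\lan K^N_s(h^N(s))\,\sigma(\nabla_Nh^N(s)),dw^N_s\bigr\ran.
\end{equation}

\begin{prop}\label{prop:resp}
Let $h$ solve \eqref{eq:pde} and let $s\le t$. If $\zeta^N\in b^N+\cH_N$
converges to $h(s)$ in $L^2(D)$, then $K^N_s(\zeta^N)$ converges to
$K_s:=U(t,s)^*g$ strongly in $L^2(D)$.
\end{prop}

The sequence $\zeta^N$ is arbitrary and $K^N_s$ is bounded. Therefore, for
random $\zeta^N$ converging to $h(s)$ in probability,
\begin{equation}\label{eq:Kp}
E\|K^N_s(\zeta^N)-K_s\|^2\to0.
\end{equation}

Now consider $Y^N=\sum_i\lan\Psi^N(t_i),g_i\ran$. In the rest of this subsection
and in Section 4.4, $\Phi^N_s$, $K^N_s$ and $K_s$ denote the sums, over the $i$
with $t_i\ge s$, of the objects attached to $(t_i,g_i)$. By \eqref{eq:CO},
\begin{equation}\label{eq:dec}
Y^N=Z^N+M^N_T,\qquad
Z^N=N^{d/2}\bigl(\Phi^N_0(h^N(0))-E[\Phi^N_0(h^N(0))]\bigr).
\end{equation}
Here $M^N$ is a continuous martingale with $M^N_0=0$ and quadratic variation
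\begin{equation}\label{eq:qv}
\cV^N:=\lan M^N\ran_T
=\int_0^T\|K^N_s(h^N(s))\,\sigma(\nabla_Nh^N(s))\|^2ds\le C.
\end{equation}

\begin{lem}\label{lem:qv}
Suppose that \eqref{eq:le} holds and that $h^N(s)\to h(s)$ in probability for
every $s$. Then $\cV^N$ converges in probability to
$\cV:=\int_QK_s(u)^2\chi(\nabla h(s,u))\,dsdu$.
\end{lem}

\begin{proof}
Since $\sigma$ is bounded, \eqref{eq:Kp} and dominated convergence in $s$ allow
us to replace $K^N_s(h^N(s))$ by $K_s$ in \eqref{eq:qv}. By \eqref{eq:le}, the
bounded functions $\sigma(\nabla_Nh^N)^2-\sigma(\Xi^N)^2$ tend to $0$ in measure.
As $K^2$ is integrable, we may then replace $\sigma(\nabla_Nh^N)$ by
$\sigma(\Xi^N)$. Finally, apply Lemma \ref{lem:av}(ii) to $X=K^2\sigma(\Xi)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}, finite dimensional distributions]
Apply Assumption \ref{as}-(2) to the function
$\zeta\mapsto\Phi^N_0(\zeta)-\lan\zeta,K_0\ran$. Its gradient is the projection
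of $K^N_0(\zeta)-K_0$ on $\cH_N$. So \eqref{eq:Kp} shows that
\[
E\bigl[(Z^N-\lan\Psi^N(0),K_0\ran)^2\bigr]\to0.
\]
By \eqref{eq:qv}, $\exp\{iM^N+\frac12\lan M^N\ran\}$ is a bounded martingale,
whence
\[
E\exp\{iY^N+\tfrac12\cV^N\}=E\exp\{iZ^N\}.
\]
Lemma \ref{lem:qv} and Assumption \ref{as}-(3) now give
$E[e^{iY^N}]\to e^{-\cV/2}E[e^{i\lan\Psi_0,K_0\ran}]$. By \eqref{eq:mild}, this
limit equals $E\exp\{i\sum_j\lan\Psi(t_j),g_j\ran\}$. The $g_j$ are arbitrary,
so the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:resp}}

The case $s=t$ is clear, because the projections on $\cH_N$ converge strongly to
the identity. The dynamics is homogeneous in time, so we may take $s=0<t$. Let
$h^N$ start from $\zeta^N$.

\subsubsection{Weak Convergence}

Let $v^N(0)\in\cH_N$ converge in $L^2(D)$ to an arbitrary $v_0$, and put
$v(r)=U(r,0)v_0$. We apply Proposition \ref{prop:two} to \eqref{eq:tan}, with
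boundary datum $0$ and
\[
A^N(q)=F'(\nabla_Nh^N)q,\qquad S^N(q)=\sigma'(\nabla_Nh^N)q,\qquad
R^N(q)=G'(\nabla_Nh^N)q.
\]
As the family of triples we take $(\Theta,F'(\Xi)\Theta,\sigma'(\Xi)\Theta)$,
where $\Theta_{r,u}=\Theta_{\nabla h(r,u),\nabla v(r,u)}$, and we take
$\Gamma=G'(\Xi)\Theta$. By Lemma \ref{lem:cor} these families are square
integrable, and \eqref{eq:macro} is the linearized equation solved by $v$. The
first term in \eqref{eq:res} is
\[
\tn{\{F'(\nabla_Nh^N)-F'(\Xi^N)\}\Theta^N}.
\]
The law of $(\Xi^N,\Theta^N)$ under the product of $P$ and Lebesgue measure on
$Q$ does not depend on $N$. Hence $\Xi^N$ is tight and $|\Theta^N|^2$ is
uniformly integrable. By \eqref{eq:le} and the continuity of $F'$, the bounded
factor in braces tends to $0$ in measure. So this term tends to $0$, and the
other two are treated in the same way.

We conclude that $E\|v^N(t)-U(t,0)v_0\|^2\to0$. By \eqref{eq:K}, $K^N_0(\zeta^N)$
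converges weakly to $K_0$. It then converges strongly in $H^{-1}(D)$, into which
$L^2(D)$ embeds compactly. The same is true with any initial time $r\le t$, and
$h^N(r)\to h(r)$ in probability by Theorem \ref{thm:hl}. Therefore
\begin{equation}\label{eq:weak}
\int_0^tE\|K^N_r(h^N(r))-K_r\|_{H^{-1}}^2\,dr\to0.
\end{equation}

\subsubsection{Strong Convergence}

Let now $v^N(0)\in\cH_N$ be any sequence with $\|v^N(0)\|\le1$. Differentiating
the identity $\Phi^N_0(\zeta)=E[\Phi^N_r(h^N(r))]$ and averaging over
$r\in(0,\tau)$, where $\tau<t$, we obtain
\begin{equation}\label{eq:avg}
\lan K^N_0(\zeta^N),v^N(0)\ran
=\frac1\tau\int_0^\tau E\lan K^N_r(h^N(r)),v^N(r)\ran\,dr.
\end{equation}
By \eqref{eq:int} and \eqref{eq:K},
\[
|\lan K^N_r(h^N(r))-K_r,v^N(r)\ran|
\le C\bigl(\|K^N_r(h^N(r))-K_r\|_{H^{-1}}+N^{-1}\bigr)\|v^N(r)\|_{1,N}.
\]
In view of \eqref{eq:en} and \eqref{eq:weak}, we may replace $K^N_r(h^N(r))$ by
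$K_r$ in \eqref{eq:avg}, with an error which vanishes as $N\to\infty$ for fixed
$\tau$.

Given $\e>0$, choose $\theta\in C_c^\infty(D)$ such that $\|K_r-\theta\|\le\e$
for all small $r\ge0$. This is possible because $r\mapsto K_r$ is continuous.
From \eqref{eq:tan} and \eqref{eq:en}, for large $N$,
\[
|E\lan\theta,v^N(r)-v^N(0)\ran|\le C_\theta E\int_0^r\|\nabla_Nv^N\|\,dr'
\le C_\theta'\sqrt r.
\]
Thus, for small $\tau$,
\[
\limsup_{N\to\infty}|\lan K^N_0(\zeta^N)-K_0,v^N(0)\ran|
\le C\e+C_\theta'\sqrt\tau.
\]
Let $\tau\to0$ and then $\e\to0$. Since $v^N(0)$ is arbitrary, the projection of
$K^N_0(\zeta^N)-K_0$ on $\cH_N$ tends to $0$ in norm. The projection of $K_0$
tends to $K_0$, and the proof is complete. \qed

\subsection{Tightness}

Let $s\le t$ and $g\in L^2(D)$, and let $g^N$ be the projection of $g$ on
$\cH_N$. We use \eqref{eq:dec} for $Y^N=\lan\Psi^N(t)-\Psi^N(s),g\ran$. At times
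$r\in(s,t]$ its response is bounded by $C\|g^N\|$. For $r\le s$, \eqref{eq:tan}
and \eqref{eq:en} give
\[
|E\lan v^N(t)-v^N(s),g\ran|\le L\|v^N(r)\|,\qquad
L:=C(t-s)^{1/2}\|g^N\|_{1,N},
\]
so the response is bounded by $L$. Hence $\cV^N\le CL^2$, and
$E[(M^N_T)^4]\le CL^4$ by Burkholder's inequality. Assumption \ref{as}-(2) gives
$E[(Z^N)^2]\le CL^2$. Applied to truncations of $(Z^N)^2$, it gives
$E[(Z^N)^4]\le CL^4$. Thus
\[
E\lan\Psi^N(t)-\Psi^N(s),g\ran^4\le C(t-s)^2\|g^N\|_{1,N}^4.
\]
Fix $\theta\in C_c^\infty(D)$ and let $g$ be $\theta\cos(2\pi k\cdot u)$ or
$\theta\sin(2\pi k\cdot u)$, $k\in\Z^d$. Then $\|g^N\|_{1,N}\le C_\theta(1+|k|)$
for all $k$ as soon as $N$ is large. By Minkowski's inequality, for $m'>d/2+1$,
\[
E\|\theta\Psi^N(t)-\theta\Psi^N(s)\|_{H^{-m'}(\T^d)}^4\le C_\theta(t-s)^2.
\]
Moreover $E\|\theta\Psi^N(0)\|^2_{H^{-m'}(\T^d)}$ is bounded, by Assumption
\ref{as}-(2). The embedding $H^{-m'}(\T^d)\subset H^{-m}(\T^d)$ is compact for
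$m>m'$. So Kolmogorov's criterion shows that $\theta\Psi^N$ is tight in
$C([0,T],H^{-m}(\T^d))$. This completes the proof of Theorem \ref{thm:clt}. \qed

\subsection{Proof of Theorem \ref{thm:mdp}}

Here $Z^N=0$. For $\e>0$ let $\mathcal B_N=\{|\cV^N-\cV|>\e\}$. We first show
that, for some $c>0$ and all large $N$,
\begin{equation}\label{eq:exp}
P(\mathcal B_N)\le e^{-cN^d}.
\end{equation}
Otherwise, along a subsequence, $\tilde P=P(\,\cdot\mid\mathcal B_N)$ has
relative entropy $H_N=o(N^d)$ with respect to $P$. By F\"ollmer's form of
Girsanov's theorem \cite{Fo}, there is an adapted $\alpha$ such that the
processes $\tilde w(x)=w^N(x)-\int\alpha(x)dt$ are independent Brownian motions
under $\tilde P$, and
\[
\tilde E\int_0^T\sum_{x\in D_N}\alpha_t(x)^2dt\le2H_N.
\]
Thus $\tn\alpha\to0$ under $\tilde P$. The process $h^N$ solves
\eqref{eq:scaled} driven by $\tilde w$, with the additional drift
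$\sigma(\nabla_Nh^N)\alpha$. We include this drift in $R^N$, which does not
affect \eqref{eq:res}. Proposition \ref{prop:two}, with correctors built from
$\tilde w$, shows that the hypotheses of Lemma \ref{lem:qv} hold under
$\tilde P$. Since $K^N_s$ is a deterministic function, \eqref{eq:Kp} remains
valid, and the lemma gives $\tilde P(\mathcal B_N)\to0$. This contradicts
$\tilde P(\mathcal B_N)=1$, and proves \eqref{eq:exp}.

Write $a=a_N$ and $M=M^N_T$. By \eqref{eq:qv}, $E[e^{aM-a^2\cV^N/2}]=1$ and
$E[e^{2aM}]\le e^{Ca^2}$. Schwarz's inequality, \eqref{eq:exp} and $a^2=o(N^d)$
give $E[e^{aM};\mathcal B_N]\to0$. Splitting the expectations according to
$\mathcal B_N$, we obtain
\[
(1-o(1))\,e^{a^2(\cV-\e)/2}\le E[e^{aM}]\le e^{a^2(\cV+\e)/2}+o(1).
\]
By \eqref{eq:mild}, $\cV$ is the variance appearing in the theorem. \qed

\section{Invariant Measures of the SPDE}

In this section $G=0$, and $\T^d\setminus D$ has non-empty interior. Then
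$\|e\|\le C\|\nabla_Ne\|$ on $\cH_N$, and the Poincar\'e inequality holds on
$H^1_0(D)$. The limit shape $h_\infty\in b+H^1_0(D)$ is the unique weak solution
of $\dv\bar F(\nabla h_\infty)+f=0$. It is curved in general, and plays the role
of the Vershik curve in \cite{FSSX}. Let
\[
\mathcal A=\dv\bigl(\bar F'(\nabla h_\infty)\nabla\,\cdot\,\bigr)
\]
with zero boundary values. Its semigroup on $L^2(D)$ decays exponentially.

\subsection{General Case}

\begin{thm}\label{thm:inv}
The process $h^N$ has a unique invariant measure $\mu^N$. The sequence $\mu^N$
satisfies Assumption \ref{as} with $h_0=h_\infty$, where $\Psi_0$ is the
centered Gaussian field with
\begin{equation}\label{eq:cov}
E\lan\Psi_0,g\ran^2=\int_0^\infty
\bigl\|\sqrt{\chi(\nabla h_\infty)}\,e^{s\mathcal A^*}g\bigr\|^2ds.
\end{equation}
This is the only invariant law of the SPDE \eqref{eq:spde} with $h=h_\infty$
among the fields satisfying $E\lan\Psi,g\ran^2\le C\|g\|^2$.
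\end{thm}

\begin{proof}
By \eqref{eq:mon} and the Poincar\'e inequality there is $\lambda>0$,
independent of $N$, such that two solutions with the same noise satisfy
\begin{equation}\label{eq:con}
E\|h^N(t)-\tilde h^N(t)\|^2\le e^{-2\lambda t}E\|h^N(0)-\tilde h^N(0)\|^2.
\end{equation}
The solutions of \eqref{eq:tan} decay in the same way. Similarly
$\frac d{dt}E\|h^N-b^N\|^2\le C-\lambda E\|h^N-b^N\|^2$. Hence $\mu^N$ exists
and is unique, its second moment is bounded in $N$, and the law of $h^N(t)$
converges to it in the quadratic Wasserstein distance.

Let $h^N$ be stationary, and let $\tilde h^N$ start from deterministic data
converging to $h_\infty$. By \eqref{eq:con} and Theorem \ref{thm:hl},
$\limsup_NE\|h^N(t)-h_\infty\|^2\le Ce^{-2\lambda t}$ for every $t$. The left
side does not depend on $t$, so condition (1) holds.

Let $P_t$ be the semigroup of $h^N$ and let $\Phi\in C^1$ have bounded gradient.
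The decay in \eqref{eq:tan} and Schwarz's inequality give
$\|\grad P_t\Phi\|^2\le e^{-2\lambda t}P_t\|\grad\Phi\|^2$. The Clark-Ocone
formula for $\Phi(h^N(t))$ then yields
\[
N^d\bigl\{P_t(\Phi^2)-(P_t\Phi)^2\bigr\}
\le\frac{\|\sigma\|_\infty^2}{2\lambda}P_t\|\grad\Phi\|^2.
\]
Letting $t\to\infty$, we obtain condition (2).

For condition (3), use \eqref{eq:dec} for $\lan\Psi^N(t),g\ran$ in the
stationary process. Since $\|K^N_0\|\le e^{-\lambda t}\|g\|$, condition (2)
gives $E[(Z^N)^2]\le Ce^{-2\lambda t}\|g\|^2$. By Lemma \ref{lem:qv}, the
martingale part converges in law to a centered Gaussian variable, whose variance
is the integral in \eqref{eq:cov} restricted to $(0,t)$. The law of
$\lan\Psi^N(t),g\ran$ does not depend on $t$, so we conclude by letting
$t\to\infty$.

The last assertion follows from \eqref{eq:mild}, since
$U(t,s)=e^{(t-s)\mathcal A}$ and $e^{t\mathcal A^*}g\to0$.
\end{proof}

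Theorem \ref{thm:clt} therefore applies to the stationary process as well. This
includes non-reversible steady states, for which $\mu^N$ is not explicit.

\subsection{Gibbs Case}

Consider the $\nabla\phi$ model (A) with even $V$, and let $\mathfrak s$ be its
surface tension. The invariant measure of $\phi$ is the Gibbs measure
\begin{equation}\label{eq:gibbs}
\frac1{Z_N}\exp\Bigl\{-\sum_x\sum_{i=1}^dV(\phi(x+e_i)-\phi(x))
+\frac1N\sum_{x\in D_N}f(\tfrac xN)\phi(x)\Bigr\}\prod_{x\in D_N}d\phi(x).
\end{equation}

\begin{cor}\label{cor:gibbs}
Under \eqref{eq:gibbs}, the field $N^{d/2-1}(\phi([Nu])-E[\phi([Nu])])$, tested
against functions in $L^2(D)$, converges in law to the centered Gaussian field
with covariance operator
\[
\Bigl(-\dv\bigl(\operatorname{Hess}\mathfrak s(\nabla h_\infty)\nabla\,\cdot\,
\bigr)\Bigr)^{-1}.
\]
\end{cor}

\begin{proof}
The law of $\Xi_p$ is invariant for the gradient dynamics, shift ergodic and of
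tilt $p$. Funaki and Spohn \cite{FSp} proved that the only such square
integrable law is the gradient Gibbs measure of tilt $p$, and that the mean of
$V'(\phi(e_i)-\phi(0))$ under it is $\partial_i\mathfrak s(p)$. Hence
$\bar F'=\operatorname{Hess}\mathfrak s$, and $\mathcal A$ is self-adjoint.
Since $\chi=2$, the integral \eqref{eq:cov} equals
$\lan g,(-\mathcal A)^{-1}g\ran$.
\end{proof}

\begin{rem}
For affine $h_\infty$ the limit is the Gaussian free field of \cite{NS},
\cite{GOS}, \cite{M}. Every smooth profile $h_0$ with boundary values $b$ is of
the form $h_\infty$, with $f=-\dv\bar F(\nabla h_0)$. The measures
\eqref{eq:gibbs} are then the local Gibbs states with profile $h_0$. By Theorem
\ref{thm:inv} they are admissible initial laws in Theorem \ref{thm:clt}, for any
of the dynamics \eqref{eq:sde} with the same $\cN$, $D$ and $b$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AD} S.~Armstrong and P.~Dario, Quantitative hydrodynamic limits of the
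Langevin dynamics for gradient interface models, \emph{Electron. J. Probab.}
\textbf{29} (2024).
\bibitem{AFK} S.~Armstrong, S.~Ferguson and T.~Kuusi, Homogenization,
linearization, and large-scale regularity for nonlinear elliptic equations,
\emph{Comm. Pure Appl. Math.} \textbf{74} (2021).
\bibitem{AW} S.~Armstrong and W.~Wu, $C^2$ regularity of the surface tension for
the $\nabla\phi$ interface model, \emph{Comm. Pure Appl. Math.} \textbf{75} (2022).
\bibitem{CDS} P.~Cardaliaguet, N.~Dirr and P.~E.~Souganidis, Scaling limits and
stochastic homogenization for some nonlinear parabolic equations,
\emph{J. Differential Equations} \textbf{307} (2022).
\bibitem{CY} C.~C.~Chang and H.-T.~Yau, Fluctuations of one-dimensional
Ginzburg-Landau models in nonequilibrium, \emph{Comm. Math. Phys.} \textbf{145}
(1992).
\bibitem{FN} J.~Fischer and S.~Neukamm, Optimal homogenization rates in
stochastic homogenization of nonlinear uniformly elliptic equations and systems,
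\emph{Arch. Ration. Mech. Anal.} \textbf{242} (2021).
\bibitem{Fo} H.~F\"ollmer, Time reversal on Wiener space, in \emph{Lecture Notes
in Math.} \textbf{1158}, Springer, 1986.
\bibitem{FS} T.~Funaki and M.~Sasada, Hydrodynamic limit for an evolutional
model of two-dimensional Young diagrams, \emph{Comm. Math. Phys.} \textbf{299}
(2010).
\bibitem{FSSX} T.~Funaki, M.~Sasada, M.~Sauer and B.~Xie, Fluctuations in an
evolutional model of two-dimensional Young diagrams, \emph{Stochastic Process.
Appl.} \textbf{123} (2013); arXiv:1112.2352.
\bibitem{FSp} T.~Funaki and H.~Spohn, Motion by mean curvature from the
Ginzburg-Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.}
\textbf{185} (1997).
\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn, Equilibrium fluctuations for
$\nabla\varphi$ interface model, \emph{Ann. Probab.} \textbf{29} (2001).
\bibitem{JM} M.~Jara and O.~Menezes, Non-equilibrium fluctuations of interacting
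particle systems, arXiv:1810.09526.
\bibitem{LS} C.~Landim and S.~Sethuraman, Non-equilibrium fluctuations of
gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.
\bibitem{L} J.-L.~Lions, \emph{Quelques m\'ethodes de r\'esolution des
probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
\bibitem{M} J.~Miller, Fluctuations for the Ginzburg-Landau $\nabla\phi$
interface model on a bounded domain, \emph{Comm. Math. Phys.} \textbf{308} (2011).
\bibitem{NS} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of
some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.}
\textbf{183} (1997).
\bibitem{NV} S.~Neukamm and M.~Varga, Stochastic unfolding and homogenization of
spring network models, \emph{Multiscale Model. Simul.} \textbf{16} (2018).
\bibitem{Ni} T.~Nishikawa, Hydrodynamic limit for the Ginzburg-Landau
$\nabla\phi$ interface model with boundary conditions, \emph{Probab. Theory
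Related Fields} \textbf{127} (2003).
\bibitem{Nu} D.~Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd
ed., Springer, 2006.
\end{thebibliography}

\end{document}
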